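\documentclass[a4paper,10pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm,amsfonts}
\usepackage{hyperref}
\usepackage[capitalise]{cleveref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{conjecture}{Conjecture}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\def\zz{\mathbb{Z}}
\def\rr{\mathbb{R}}
\def\ff{\mathbb{F}}

\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\id}{id}

\title{Half-connected selections and the topological Hedetniemi conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We disprove the topological Hedetniemi conjecture, which asserts that the $\zz_2$-index of a product of two free $\zz_2$-complexes is the smaller of their indices.  For every $n$ we construct two complexes of index at least $4n/3-O(1)$ whose product has index at most $n$.

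We expand a sphere by highly connected fibers.  For suitable fibers, the Borsuk--Ulam property survives with half of the connectivity that an equivariant selection would need.  The argument covers all cyclic $p$-groups and generalized quaternion groups, so the product formula fails for every nontrivial finite group.  As an application, we obtain counterexamples to Hedetniemi's conjecture in which the chromatic numbers of both factors are certified by Lov\'asz's topological bound.
\end{abstract}

\maketitle

\section{Introduction}

Many applications of the Borsuk--Ulam theorem \cite{Borsuk1933} in combinatorics pass through a single invariant, the index of a space with a free group action \cite{Matousek2003}.  The best known example is Lov\'asz's lower bound for the chromatic number of a graph \cite{Lovasz1978}.  We study how the index behaves under products.

\begin{definition}
Let $G$ be a nontrivial finite group and let $G^{*(n+1)}$ be the join of $n+1$ copies of $G$.  The index $\ind X$ of a finite free $G$-complex $X$ is the least $n$ for which there is a continuous $G$-equivariant map $X\to G^{*(n+1)}$.
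\end{definition}

For $G=\zz_2$ the target is the sphere $S^n$ with the antipodal action, and the Borsuk--Ulam theorem says that $\ind S^n=n$.  If $G$ acts diagonally on $X\times Y$, the two projections show that $\ind(X\times Y)\le\min\{\ind X,\ind Y\}$.  The following statement arose in independent work of Matsushita and Wrochna.

\begin{conjecture}[Topological Hedetniemi conjecture \cite{Matsushita2019,Wrochna2019}]\label{conj:main}
For all finite free $\zz_2$-complexes $X$ and $Y$,
\[
\ind(X\times Y)=\min\{\ind X,\ind Y\}.
\]
\end{conjecture}

The name comes from Hedetniemi's conjecture \cite{Hedetniemi1966} that the chromatic number of a categorical product of two graphs is the smaller of their chromatic numbers.  The two statements are related as follows.

\begin{theorem}[Matsushita 2019 \cite{Matsushita2019}, Wrochna 2019 \cite{Wrochna2019}]
Hedetniemi's conjecture implies \cref{conj:main}.
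\end{theorem}

Shitov disproved Hedetniemi's conjecture \cite{Shitov2019}, and Zhu showed that it fails by a factor of at least $2-o(1)$ \cite{Zhu2020}.  These results do not decide \cref{conj:main}, since a graph of large chromatic number need not give a space of large index.  In fact, the evidence on the topological side was positive.  Wrochna proved the formula when $\ind(X\times Y)\le1$ \cite{Wrochna2019}.  The analogous formula holds for the coindex, the largest dimension of a sphere that maps equivariantly to the space; see \cite{Simonyi2010} for its consequences for graphs.  Daneshpajouh, Karasev, and Volovikov proved the analogue for the homological index, and proved \cref{conj:main} when one factor is a sphere \cite{Daneshpajouh2023}.

Our main result shows that the conjecture fails by a constant factor.

\begin{theorem}[Failure of the product formula]\label{thm:main}
There is a constant $C$ such that for every integer $n\ge0$ there are finite free simplicial $\zz_2$-complexes $X$ and $Y$ with
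\[
\ind(X\times Y)\le n\qquad\mbox{and}\qquad\min\{\ind X,\ind Y\}\ge\frac{4n}{3}-C.
\]
\end{theorem}

The same question has been asked for other groups.  Bui and Daneshpajouh showed that the product formula can hold for $G$ only if $G$ is a cyclic $p$-group or a generalized quaternion $2$-group \cite{Bui2024}.  We know of no earlier counterexample for any of these groups.  We give counterexamples for all of them in \cref{thm:groups}.

Our construction loosely resembles Sober\'on's work on selection structures \cite{Soberon2026}.  There, each vertex of a complex is replaced by a fiber of possible choices, and each simplex of a triangulated sphere is assigned a subcomplex of this expansion.  If the assigned subcomplexes are $(d-1)$-connected, one can make an equivariant selection over $S^d$, one skeleton at a time.  The theorems of Borsuk--Ulam and Volovikov \cite{Volovikov1996} then apply to the expansion.

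We also replace each point of a sphere by a space of choices, namely the null-homotopies of a fixed map.  However, a counterexample needs an expansion that satisfies the Borsuk--Ulam theorem and admits \emph{no} equivariant selection.  We show that this can happen.  If the fixed map is a multiple of $2$, then fibers that are only about $d/2$-connected already preserve the cohomological form of the Borsuk--Ulam theorem in dimension $d$.  This gives the factor $Y$.  The factor $X$ is a sphere with a family of discs attached along the fixed map.  Each point of $Y$ then provides a retraction of $X$ to the sphere, which bounds the index of the product.

The lower bound for $\ind X$ is invisible to ordinary cohomology, and we deduce it from the Segal conjecture for $\zz_p$.  The use of stable Euler classes to bound an index is not new; see Stolz \cite{Stolz1989}.  The idea that a product can annihilate a homotopical obstruction also underlies Iwase's counterexample to Ganea's conjecture \cite{Iwase1998}.

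\cref{sec:selection} contains the selection lemmas, and \cref{sec:products} contains the construction.  In \cref{sec:specializations} we deduce \cref{thm:main} and its analogue for every finite group.  \cref{sec:applications} gives the application to graph colorings.

\section{Selections from half-connected fibers}\label{sec:selection}

Throughout, $G$ is a finite group, $p$ is a prime, and all spaces are compactly generated.  A $G$-map is a continuous equivariant map.  The group acts on mapping spaces by conjugation, so the fixed points of a mapping space are the $G$-maps.  Base points are always fixed.

A map is $q$-connected if its homotopy fibers are $(q-1)$-connected.  We write $H^*_G(Y)=H^*(EG\times_GY;\ff_p)$ for Borel cohomology.  A $G$-map that is $q$-connected as an ordinary map induces an isomorphism on $H^j_G$ for $j<q$ and an injection for $j=q$.

We first record the standard skeleton-by-skeleton argument, which is the selection step used in \cite{Soberon2026}.

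\begin{lemma}[Selection over skeleta]\label{lem:skeleta}
Let $B$ be a finite free $G$-complex of dimension $d$.
\begin{enumerate}
\item There is a $G$-map from $B$ to any $(d-1)$-connected $G$-space.  Any two $G$-maps from $B$ to a $d$-connected $G$-space are $G$-homotopic.
\item Suppose that a $G$-map between two $G$-equivariant fiber bundles over $B$ is $q$-connected on each fiber.  Then the induced maps between the spaces of sections, and between the spaces of equivariant sections, are $(q-d)$-connected.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), extend the map or the homotopy over one cell of each orbit, in order of dimension, and use the action to define it on the other cells.

For (2), equivariant sections are the sections of the quotient bundles over $B/G$, so it is enough to consider all sections over a base $B'$ of dimension $d$.  Let $j\le q-d$.  Take a family of sections of the second bundle parametrized by the disc $D^j$, with a lift over $\partial D^j$.  We must extend this lift over $D^j$, up to a homotopy relative to $\partial D^j$.  The cells of $D^j\times B'$ have dimension at most $q$ and both bundles are trivial over each cell, so this can be done one cell at a time.
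\end{proof}

Now we define the expansions that we use.  Let $T=\Omega R$ be the loop space of a pointed $G$-space $R$, and let $*$ be the constant loop.  For $t\in T$, we write $t^p$ for the concatenation of $p$ copies of $t$.

\begin{definition}
Let $Y$ be a $G$-space and let $z:Y\to T$ be a $G$-map.  The expansion of $Y$ along $z^p$ is the $G$-space
\[
Y(z^p)=\{(y,\omega): y\in Y,\ \omega:[0,1]\to T,\ \omega(0)=z(y)^p,\ \omega(1)=*\}.
\]
\end{definition}

By construction, the pullback of $z^p$ to $Y(z^p)$ is $G$-homotopic to the constant map.  If $T$ is $(\kappa-1)$-connected, the fibers of the projection $Y(z^p)\to Y$ are $(\kappa-2)$-connected.  Selection over skeleta therefore works up to dimension $\kappa-1$.  In cohomology we can go twice as far.

\begin{lemma}[Half-connected selection]\label{lem:half}
Let $\kappa\ge2$ and suppose that $T$ is $(\kappa-1)$-connected.  Then the projection induces an injection $H^j_G(Y)\to H^j_G(Y(z^p))$ for every $j\le2\kappa-2$.
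\end{lemma}

\begin{proof}
Write $Y'=Y(z^p)$.  Define $s_0,s_1:Y\to Y\times T$ by
\[
s_0(y)=(y,z(y)^p),\qquad s_1(y)=(y,*).
\]
Let $Q$ be the double mapping cylinder of two copies of the projection $Y'\to Y$.  The formula $(y,\omega,t)\mapsto(y,\omega(t))$ defines a $G$-map $Q\to Y\times T$ over $Y$, which restricts to $s_0$ and $s_1$ on the two ends.

The projection $Y'\to Y$ is a fibration with fiber homotopy equivalent to $\Omega T$.  Homotopy fibers commute with homotopy pushouts \cite{Puppe1974}.  Hence, on homotopy fibers over a point of $Y$, the map $Q\to Y\times T$ is equivalent to the evaluation map $\Sigma\Omega T\to T$.  By Ganea's theorem \cite{Ganea1965}, the homotopy fiber of the evaluation map is the join $\Omega T*\Omega T$, which is $(2\kappa-2)$-connected.  So $Q\to Y\times T$ is $(2\kappa-1)$-connected, and
\[
H^j_G(Y\times T)\cong H^j_G(Q)\qquad\mbox{for }j\le2\kappa-2.
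\]

Suppose that $x\in H^j_G(Y)$ vanishes on $Y'$.  By the Mayer--Vietoris sequence of $Q$, some class on $Q$ restricts to $x$ on the first end and to $0$ on the second.  Thus there is $v\in H^j_G(Y\times T)$ with
\[
s_0^*v=x,\qquad s_1^*v=0.
\]

Let $\mu:Y\times T^p\to Y\times T$ concatenate the $p$ loops, and let $q_1,\dots,q_p:Y\times T^p\to Y\times T$ be the projections.  We claim that
\begin{equation}\label{eq:primitive}
\mu^*v=q_1^*v+\dots+q_p^*v.
\end{equation}
Let $W$ be the wedge of $p$ copies of $T$, each joined to the wedge point by an interval.  The natural map $W\to T^p$ is $(2\kappa-1)$-connected, so it is enough to check \eqref{eq:primitive} on $Y\times W$.  Since $Y$ is a retract of $Y\times T$, the Mayer--Vietoris sequence shows that a class on $Y\times W$ is determined by its restrictions to the $p$ copies of $Y\times T$.  On the $l$-th copy, $\mu$ is $G$-homotopic to the identity, $q_l$ is the identity, and the other projections factor through $s_1$.  Both sides of \eqref{eq:primitive} therefore restrict to $v$, which proves the claim.

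Finally, $s_0$ is the composition of $y\mapsto(y,z(y),\dots,z(y))$ with $\mu$.  Pulling back \eqref{eq:primitive} gives $x=p\cdot(\id,z)^*v=0$.
\end{proof}

\section{Products of free $G$-spaces}\label{sec:products}

For an orthogonal representation $V$, we write $S(V)$ for its unit sphere and $S^V$ for its one-point compactification, based at $\infty$.  We write $mV$ for the sum of $m$ copies of $V$, and $\rr^s$ always carries the trivial action.  Let $L$ be the sign representation of $\zz_2$ if $p=2$, and the representation of $\zz_p$ by rotations of the plane if $p$ is odd.  Let $\pi_i^S$ be the $i$-th stable homotopy group of spheres.

We need the following form of the Segal conjecture for $\zz_p$.

\begin{theorem}[Lin 1980 \cite{Lin1980}; Adams, Gunawardena, Miller 1985 \cite{Adams1985}]\label{thm:lin}
Let $\alpha\in\pi_i^S$ be a nonzero element whose order is a power of $p$.  There is a positive integer $c$ with the following property.  For all $m,s\ge0$ and $c'\ge c$, no pointed $\zz_p$-map
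\[
S^{(m+c')L\oplus\rr^{i+s}}\to S^{mL\oplus\rr^s}
\]
restricts on fixed points to a map $S^{i+s}\to S^s$ that represents $\alpha$.
\end{theorem}

This is the statement that $\alpha$ has a root invariant; see \cite{Bruner1995} for $p=2$.  Let us recall how it follows from the usual formulation.  Let $P_c$ be the Thom spectrum of $-cL$ over $B\zz_p$.  There is an exact sequence
\[
\pi_i^{\zz_p}(S^{-cL})\longrightarrow\pi_i^S\longrightarrow\pi_{i-1}(P_c),
\]
where the first map takes fixed points and the second is induced by compatible maps $S^{-1}\to P_c$.  The cited theorems say that $S^{-1}\to\operatorname{holim}_cP_c$ is a $p$-completion (see \cite[\S16]{Greenlees1995}).  In each degree, the homotopy groups of $P_c$ are finite for large $c$, so there is no $\lim^1$ term.  Hence $\alpha$ has nonzero image in $\pi_{i-1}(P_c)$ for all large $c$.  A map as in the theorem would contradict exactness.

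\begin{theorem}[Cyclic and quaternion groups]\label{thm:groups}
Let $G$ be a nontrivial cyclic $p$-group or a generalized quaternion $2$-group.  There is a constant $C$, depending only on $G$, such that for every integer $n\ge0$ there are finite free simplicial $G$-complexes $X$ and $Y$ with
\[
\ind(X\times Y)\le n\qquad\mbox{and}\qquad\min\{\ind X,\ind Y\}\ge\frac{4n}{3}-C.
\]
\end{theorem}

\begin{proof}
In the quaternion case, let $p=2$.  Let $\rho$ be the sign representation if $G=\zz_2$, the standard representation by rotations of the plane for the other cyclic groups, and the standard representation on the quaternions in the remaining case.  Let $e\in\{1,2,4\}$ be its dimension.  The action on $S(\rho)$ is free, and the restriction of $\rho$ to the subgroup $\zz_p\subseteq G$ is a multiple of $L$.

For $M\ge1$, both $S(M\rho)$ and $G^{*(eM)}$ are free, $(eM-1)$-dimensional, and $(eM-2)$-connected.  By \cref{lem:skeleta}, each admits a $G$-map to the other.  Therefore
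\begin{equation}\label{eq:index}
\ind Z\le eM-1\quad\mbox{if and only if there is a $G$-map }Z\to S(M\rho).
\end{equation}

\medskip\noindent\emph{The parameters.}
Fix $i\ge3$ such that $\pi_i^S$ has an element of order $p^3$.  For $p=2$ we can take $i=3$, since $\pi_3^S\cong\zz_{24}$.  For odd $p$ we can take $i=2(p-1)p^2-1$, by Adams's computation of the image of $J$ \cite{Adams1966}.  Let $\gamma:S^{i+s}\to S^s$ be a pointed map that represents such an element.  Let $c$ be the integer given by \cref{thm:lin} for $\alpha=p^2[\gamma]$.  These choices depend only on $p$.

Let $N$ be a large integer, and put
\[
M=\left\lfloor\frac{4N-2c-2i-4}{3}\right\rfloor,\qquad m=M-N+c,\qquad k=N-m,\qquad\kappa=ek-i-1.
\]
We take $N$ large enough that $M>N$.  Since $k=2N-M-c$, the choice of $M$ gives $M\le2k-2i-4$.  Consequently,
\begin{equation}\label{eq:range}
eM\le2\kappa-2.
\end{equation}
We will construct $X$ and $Y$ such that $X\times Y$ admits a $G$-map to $S(N\rho)$, while neither factor admits a $G$-map to $S(M\rho)$.

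\medskip\noindent\emph{The attaching map.}
Let $B=S(N\rho)$, which has dimension $d=eN-1$.  Let $V=m\rho\oplus\rr^{i-1}$.  Consider the pointed $G$-spaces
\begin{align*}
T&=\{f:B\times S^V\to B\ :\ f(b,\infty)=b\mbox{ for all }b\in B\},\\
U&=\Map_*\left(S^{V\oplus\rr\oplus\rr^s},S^{N\rho\oplus\rr^s}\right).
\end{align*}
The maps in these spaces are not required to be equivariant.  The base point of $T$ is the projection to $B$.  We regard $T$, $U$, and $\Map(B,U)$ as loop spaces by means of the first coordinate of $\rr^{i-1}$.  Since $\pi_j(U)=\pi_{j+em+i+s}(S^{eN+s})$ vanishes for $j<ek-i$, the space $U$ is $\kappa$-connected.

For $b\in B$, let $\st_b:B\to S^{b^\perp}$ be the stereographic projection from $b$, so that $\st_b(b)=\infty$.  Define $\Theta:T\to\Map(B,U)$ by
\begin{equation}\label{eq:theta}
\Theta(f)(b)(v,t,w)=\bigl(\st_b(f(b,v))+tb,\ w\bigr).
\end{equation}
Here the right side is read as $\infty$ if any of its terms is $\infty$.  The map $\Theta$ is equivariant.  It is also a loop map, since the same formula applies when the loop coordinate is omitted from $V$.

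The space $T$ is the space of sections of a bundle over $B$ whose fiber over $b$ is $\Map_*(S^V,S^{b^\perp})$.  On this fiber, $\Theta$ is the $(s+1)$-fold suspension.  By the Freudenthal suspension theorem, it is $(2d-1-\dim V)$-connected on each fiber.  We have
\[
(2d-1-\dim V)-d=(eN-2)-(em+i-1)=\kappa.
\]
By \cref{lem:skeleta}, both $\Theta$ and its restriction $T^G\to\Map(B,U)^G$ are $\kappa$-connected.

Since $V\oplus\rr\oplus\rr^s=m\rho\oplus\rr^{i+s}$, the composition
\[
\beta:\ S^{m\rho}\wedge S^{i+s}\xrightarrow{\ \id\wedge\gamma\ }S^{m\rho}\wedge S^s\hookrightarrow S^{N\rho}\wedge S^s
\]
is a fixed point of $U$.  Let $\iota:U\to\Map(B,U)$ be the inclusion of the constant maps.  The restriction of $\Theta$ to fixed points is surjective on path components.  So there is $\psi\in T^G$ such that $\Theta(\psi)$ is joined to $\iota(\beta)$ by a path of fixed points.  Put
\[
\varphi=(\psi^p)^p\in T^G.
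\]
Then $\varphi:B\times S^V\to B$ is a $G$-map, and $\Theta(\varphi)$ is joined to $\iota(\beta^{p^2})$ by a path of fixed points.

\medskip\noindent\emph{The factor $X$.}
Let $D$ be the unit disc of $V\oplus\rr$.  We identify its boundary with $S^V$, so $\infty$ is a fixed point of $\partial D$.  Define
\[
X=B\cup_\varphi(B\times D).
\]
The action on $X$ is free because the action on $B$ is free.  By equivariant simplicial approximation of $\varphi$, the space $X$ is $G$-homotopy equivalent to a finite free simplicial $G$-complex.  All our assertions are invariant under such equivalences.

Suppose that there is a $G$-map $h:X\to S(M\rho)$.  Let $j:B\to S(M\rho)$ be the standard inclusion.  Since $M>N$, the sphere $S(M\rho)$ is $d$-connected, so $h|_B$ is $G$-homotopic to $j$ by \cref{lem:skeleta}.  By the homotopy extension property, we may assume that $h|_B=j$.  Now contract $D$ along straight lines to $\infty$.  Composing with $h$ gives a $G$-homotopy
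\[
f_\tau:B\times S^V\to S(M\rho),\qquad f_0=j\varphi,\quad f_1(b,v)=j(b),\quad f_\tau(b,\infty)=j(b).
\]

Apply formula \eqref{eq:theta} to $f_\tau$, using the stereographic projection of $S(M\rho)$ from $j(b)$.  This projection extends $\st_b$.  Writing $A=S^{m\rho\oplus\rr^{i+s}}$, we obtain an equivariant null-homotopy of the composition
\[
B_+\wedge A\xrightarrow{\ \Theta(\varphi)\ }S^{N\rho\oplus\rr^s}\hookrightarrow S^{M\rho\oplus\rr^s}.
\]
By the choice of $\varphi$, the composition
\[
B_+\wedge A\longrightarrow A\xrightarrow{\ \beta^{p^2}\ }S^{N\rho\oplus\rr^s}\hookrightarrow S^{M\rho\oplus\rr^s}
\]
is also equivariantly null-homotopic, where the first map is the projection.

The mapping cone of $B_+\to S^0$ is $S^{N\rho}$.  Hence the map $A\to S^{M\rho\oplus\rr^s}$ above extends to a pointed $G$-map
\[
S^{N\rho}\wedge A=S^{(M+c)\rho\oplus\rr^{i+s}}\longrightarrow S^{M\rho\oplus\rr^s},
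\]
where we used $N+m=M+c$.  The $\zz_p$-fixed points of the domain lie in $A$.  On them, this map is the concatenation of $p^2$ copies of $\gamma$, which represents $\alpha$.  Since $\rho$ restricts to a multiple of $L$, this contradicts \cref{thm:lin}.  Therefore $X$ admits no $G$-map to $S(M\rho)$.

\medskip\noindent\emph{The factor $Y$.}
Let $u\in H^e_G(\mathrm{pt})$ be the mod $p$ Euler class of $\rho$.  No power of $u$ vanishes, since its restriction to $\zz_p$ is a power of the Euler class of $L$.  On the other hand, $u^M$ vanishes in $H^*_G(S(M\rho))$.  So a $G$-space on which $u^M\ne0$ admits no $G$-map to $S(M\rho)$.

We start with $Y_0=G^{*(eM+1)}$.  This space is $(eM-1)$-connected, so $u^M\neq0$ on $Y_0$.  We will expand it twice.

First, let $z_0:Y_0\to U$ be the constant map with value $\beta$, and let $Y_1=Y_0(z_0^p)$.  By \cref{lem:half} and \eqref{eq:range}, we have $u^M\ne0$ on $Y_1$.  The constant map $Y_1\to U$ with value $\beta^p$ is $G$-homotopic to the base point.  Compose this homotopy with $\iota$, and precede it by a path of fixed points from $\Theta(\psi^p)$ to $\iota(\beta^p)$.  This assigns to each $y\in Y_1$, continuously and equivariantly, a path $\omega_y$ in $\Map(B,U)$ from $\Theta(\psi^p)$ to the base point.

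Second, consider the homotopy fiber of $\Theta$,
\[
F=\{(f,\omega): f\in T,\ \omega\mbox{ is a path in $\Map(B,U)$ from $\Theta(f)$ to the base point}\}.
\]
It is $(\kappa-1)$-connected.  Since $\Theta$ is an equivariant loop map, $F$ is the loop space of a pointed $G$-space, and the projection $F\to T$ preserves concatenation.  Define $z_1:Y_1\to F$ by $z_1(y)=(\psi^p,\omega_y)$, and let $Y_2=Y_1(z_1^p)$.  By \cref{lem:half} and \eqref{eq:range} again, $u^M\ne0$ on $Y_2$.  On $Y_2$, the map $z_1^p$ is equivariantly null-homotopic.  Projecting to $T$, we see that the constant map $Y_2\to T$ with value $(\psi^p)^p=\varphi$ is $G$-homotopic to the base point.

It remains to pass to a finite complex.  The class $u^M$ is nonzero on some singular cycle of $EG\times_GY_2$.  Hence there are a finite simplicial complex $K$ and a map $K\to EG\times_GY_2$ under which $u^M$ pulls back to a nonzero class.  Let $Y\to K$ be the pullback of the covering $EG\times Y_2\to EG\times_GY_2$.  Then $Y$ is a finite free simplicial $G$-complex with a $G$-map to $Y_2$, and $u^M\ne0$ on $Y$.  Therefore $Y$ admits no $G$-map to $S(M\rho)$.

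\medskip\noindent\emph{The product.}
The null-homotopy of $\varphi$ over $Y_2$, pulled back to $Y$, is a $G$-map
\[
P:B\times S^V\times[0,1]\times Y\to B
\]
with $P(b,v,0,y)=\varphi(b,v)$ and $P(b,v,1,y)=b$.  The second condition allows us to regard $P$ as a $G$-map $B\times D\times Y\to B$.  By the first condition, it agrees on the boundary with the projection $B\times Y\to B$.  These two maps therefore define a $G$-map
\[
X\times Y\to B=S(N\rho).
\]

By \eqref{eq:index}, we have shown that
\[
\ind(X\times Y)\le eN-1,\qquad\ind X\ge eM,\qquad\ind Y\ge eM.
\]
For large $n$, take $N=\lfloor(n+1)/e\rfloor$.  Then $eN-1\le n$ and $eM\ge4n/3-C$, with $C$ depending only on $G$.  For the finitely many remaining values of $n$, take $X=Y=G$ and increase $C$.
\end{proof}

\section{Specializations of \cref{thm:groups}}\label{sec:specializations}

\begin{proof}[Proof of \cref{thm:main}]
Apply \cref{thm:groups} with $G=\zz_2$.
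\end{proof}

In this case the first factor has a simple description.  It is the sphere $S^{N-1}$ with a copy of $S^{N-1}\times D$ attached, and the attaching map comes from four times an element of order $8$ in $\pi_3^S$.

\begin{remark}
The factor $Y$ admits no $G$-map from the sphere $B$.  Indeed, if $\theta:B\to Y$ were such a map, then $(b,x)\mapsto P(b,x,\theta(b))$ would extend $\varphi$ over $B\times D$.  This would give a $G$-map $X\to B$, which does not exist.  So the expansion $Y_2\to Y_0$ has no equivariant section, and \cref{lem:skeleta} cannot replace \cref{lem:half} in the proof.
\end{remark}

Together with the theorem of Bui and Daneshpajouh, \cref{thm:groups} settles the question for every finite group.

\begin{corollary}[All finite groups]
For every nontrivial finite group $G$ there are finite free $G$-complexes $X$ and $Y$ with $\ind(X\times Y)<\min\{\ind X,\ind Y\}$.
\end{corollary}

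\begin{proof}
For cyclic $p$-groups and generalized quaternion $2$-groups, apply \cref{thm:groups} with $n>3C$.  The remaining case is due to Bui and Daneshpajouh \cite{Bui2024}, and we include a short argument.

Any other nontrivial group has subgroups $H_1,H_2$ of prime order such that $H_1$ meets every conjugate of $H_2$ trivially.  If $|G|$ has two prime divisors, take subgroups of different prime orders.  Otherwise $G$ is a $p$-group with more than one subgroup of order $p$, and we take $H_1$ central and $H_2\ne H_1$.

Let $X=G\times_{H_1}H_1^{*2}$ and $Y=G\times_{H_2}H_2^{*2}$.  Each has a connected component with nontrivial stabilizer, so neither admits a $G$-map to $G$.  Their product maps to $G/H_1\times G/H_2$, which is a free $G$-set, so it has index $0$.
\end{proof}

\section{Applications to graph colorings}\label{sec:applications}

The categorical product $\Gamma_1\times\Gamma_2$ of two graphs has vertex set $V(\Gamma_1)\times V(\Gamma_2)$, and two pairs are adjacent if they are adjacent in both coordinates.  For a graph $\Gamma$, let $\Hom(K_2,\Gamma)$ be the space of pairs $(\mu,\nu)$ of probability measures on $V(\Gamma)$ such that every vertex in the support of $\mu$ is adjacent to every vertex in the support of $\nu$.  Exchanging $\mu$ and $\nu$ is a free $\zz_2$-action.  We use the index form of Lov\'asz's bound.

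\begin{theorem}[Lov\'asz 1978 \cite{Lovasz1978}; see \cite{Matousek2003}]\label{thm:lovasz}
Every finite graph $\Gamma$ with at least one edge satisfies $\chi(\Gamma)\ge\ind\Hom(K_2,\Gamma)+2$.
\end{theorem}

If \cref{conj:main} were true, then this lower bound for two graphs would also be a lower bound for the chromatic number of their product.  We show that it is not.  The passage from spaces to graphs follows the idea of \cite{Matsushita2019,Wrochna2019}, and we carry it out with Borsuk graphs.

\begin{theorem}[Topologically certified counterexamples]\label{thm:graphs}
There is a constant $C'$ such that for every $n\ge2$ there are finite graphs $\Gamma_1,\Gamma_2$ with $\chi(\Gamma_1\times\Gamma_2)\le n$ and
\[
\chi(\Gamma_l)\ge\ind\Hom(K_2,\Gamma_l)+2\ge\frac{4n}{3}-C'\qquad\mbox{for }l=1,2.
\]
\end{theorem}

\begin{proof}
Let $X_1,X_2$ be the complexes from \cref{thm:main} with $\ind(X_1\times X_2)\le n-2$.  Write each involution as $x\mapsto-x$.  Give each factor an invariant metric, and give the product the maximum metric.

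The radial projections of the facets of a regular simplex cover $S^{n-2}$ by $n$ closed sets, none of which contains an antipodal pair.  Their preimages under a $\zz_2$-map give a closed cover $Z_1,\dots,Z_n$ of $X_1\times X_2$ with $Z_j\cap(-Z_j)=\emptyset$.  Choose $\delta>0$ such that $\dist(Z_j,-Z_j)>2\delta$ for every nonempty $Z_j$, and $\dist(x,-x)>2\delta$ for every point $x$ of either factor.

Let $V(\Gamma_l)$ be a finite subset of $X_l$ whose open $\delta$-balls cover $X_l$.  Join $x$ and $x'$ when $\dist(x,-x')<2\delta$.  This defines a graph without loops.  If two vertices $\xi,\xi'$ of $\Gamma_1\times\Gamma_2$ are adjacent, then $\dist(\xi,-\xi')<2\delta$, so they do not lie in a common $Z_j$.  Therefore $\chi(\Gamma_1\times\Gamma_2)\le n$.

A partition of unity assigns continuously to each $x\in X_l$ a probability measure $\mu_x$ on the vertices of $\Gamma_l$ at distance less than $\delta$ from $x$.  By the triangle inequality, the supports of $\mu_x$ and $\mu_{-x}$ are completely joined.  Hence $x\mapsto(\mu_x,\mu_{-x})$ is a $\zz_2$-map from $X_l$ to $\Hom(K_2,\Gamma_l)$.  It follows that $\ind\Hom(K_2,\Gamma_l)\ge4(n-2)/3-C$, and \cref{thm:lovasz} finishes the proof.
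\end{proof}

In particular, \cref{thm:graphs} disproves Hedetniemi's conjecture by an argument independent of Shitov's.

We have not determined the smallest index at which \cref{conj:main} fails, and we do not know whether the ratio $4/3$ is optimal.  We also do not know whether $\ind(X\times Y)$ can stay bounded while both $\ind X$ and $\ind Y$ tend to infinity.  By the proof of \cref{thm:graphs}, such examples would give graphs of arbitrarily large chromatic number whose products have bounded chromatic number.

\end{document}
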